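\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vt}{\mathbin{\bar\otimes}}

\begin{document}

\title{Extendable E$_0$-semigroups on II$_1$ factors\\ and black noise in every dimension}
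\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that for every $k$ there is a black noise over $\R^k$ that is covariant under all similarities. It can be taken commutative, or with all of its nontrivial local algebras isomorphic to the hyperfinite II$_1$ factor. The proof has two parts. {\bf 1:} We construct a CP$_0$-semigroup on a Poisson algebra that commutes with the Euclidean motions up to a change of scale. {\bf 2:} We represent it by a semigroup of coisometries, dilate, and show that the dilation is still a continuous tensor product. As a consequence, a II$_1$ factor with separable predual carries a proper extendable E$_0$-semigroup if and only if it is a McDuff factor.
\end{abstract}

\section{Introduction}

Let $M$ be a II$_1$ factor with separable predual, acting on $L^2(M)$, and let $a^\circ$ denote right multiplication by $a\in M$. An \emph{E$_0$-semigroup} on $M$ is a semigroup $\alpha=\{\alpha_t\}_{t\ge0}$ of normal unital $*$-endomorphisms, with $\alpha_0={\rm id}$, whose orbits are weakly continuous. It is \emph{proper} if $\alpha_t$ is not onto for $t>0$. It is \emph{extendable} if there is an E$_0$-semigroup $\tilde\alpha$ on $B(L^2(M))$ such that
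\begin{equation}\label{eq:ext}
\tilde\alpha_t(a)=\alpha_t(a),\qquad \tilde\alpha_t(a^\circ)=\alpha_t(a)^\circ,\qquad a\in M .
\end{equation}

Powers \cite{Pow} began the study of E$_0$-semigroups both on $B(H)$ and on II$_1$ factors. On $B(H)$ they are classified up to cocycle conjugacy by product systems of Hilbert spaces \cite{Arv}, and extendability is the condition that makes this theory available on $M$. It was introduced, under the name regularity, by Amosov, Bulinskii and Shirokov \cite{ABS}. It was then found that the standard examples on II$_1$ factors, namely the Clifford, even Clifford and free flows, are not extendable (Bikram--Izumi--Srinivasan--Sunder \cite{BISS}, Margetts--Srinivasan \cite{MS}; see also \cite{BM}). These works leave open the following question: \emph{does any II$_1$ factor carry a proper extendable E$_0$-semigroup?}

Extendability forces $M$ to split as the tensor product of $\alpha_t(M)$ and its relative commutant. So the question asks for a continuous tensor product of II$_1$ factors. The commutative counterpart of such an object is a \emph{noise} in the sense of Tsirelson \cite{Ts04}: a translation covariant family of $\sigma$-fields, indexed by regions of $\R^k$, such that disjoint regions are independent and generate the $\sigma$-field of their union. A nontrivial noise is \emph{black} if it has no nonzero additive random variable, that is, no Gaussian or Poisson part.

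Tsirelson and Vershik \cite{TV} constructed the first black noise over $\R$, and others came from stochastic flows \cite{Ts04,LR}. Over $\R^2$, Schramm and Smirnov \cite{SS} obtained one from critical percolation, and Ellis and Feldheim \cite{EF} from the Brownian web. This raises a second question (see \cite{Ts04,EF} for background): \emph{is there a black noise over $\R^k$ for every $k\geq3$?} To our knowledge both questions have remained open. We answer them with one construction.

\medskip
\noindent{\bf Theorem. }\emph{Let $k\ge1$.
\begin{enumerate}
\item There is a commutative black noise over $\R^k$ that is covariant under all similarities of $\R^k$.
\item There is a black noise over $\R^k$, with the same covariance, in which the algebra of every region with nonempty interior is the hyperfinite II$_1$ factor.
\item A II$_1$ factor with separable predual carries a proper extendable E$_0$-semigroup if and only if it is McDuff.
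\end{enumerate}}
\medskip

Precise definitions are in Section \ref{sec:pre}. On the hyperfinite factor we obtain extendable semigroups over every cone in $\R^k$. Their extensions are of type II$_0$ along every ray (Theorem \ref{thm:E0}).

Our dilation step has a parallel in Shalit's dilation theory for commuting CP$_0$-semigroups \cite{Sh}. There, maps that commute only up to a twist are encoded as a fully coisometric representation of a product system $X$ on a space $H$. This representation is turned into an ordinary commuting semigroup of coisometries on $\bigoplus_sX(s)\otimes H$, and the desired algebra is built on a subspace of its unitary dilation. We present our dilation in this form, for the Euclidean motions and a renormalization semigroup, the twist being a change of scale.

Two ideas are borrowed. Producing blackness by an infinite cascade of finer and finer local filters goes back to \cite{TV}. Our starting algebra comes from a Poisson-type factorizable representation of a current group, as in Araki \cite{Ara}. What is new is the renormalization semigroup, and the estimates which show that its dilation is a noise, is black, and is a factor.

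Section \ref{sec:pre} fixes terminology. Section \ref{sec:overview} explains the strategy and describes the Poisson algebra. In Section \ref{sec:rep} we construct the semigroup and prove the estimates. In Section \ref{sec:dil} we dilate it and show that the result is a noise. The main theorem is proved in Section \ref{sec:main}. Section \ref{sec:prospects} lists some questions, and the appendix describes the commutative example in probabilistic terms.

\section{Preliminaries}\label{sec:pre}

\subsection{Tracial algebras}

A \emph{tracial algebra} is a von Neumann algebra with separable predual and a faithful normal tracial state $\tau$. We regard it as a subspace of its $L^2$ space, and write $\Omega$ for the vector $1$. Inner products are linear in the second variable. A trace preserving unital $*$-homomorphism is normal and injective, and it induces an isometry of $L^2$ spaces. An element of the algebra which lies in the $L^2$ space of a von Neumann subalgebra belongs to that subalgebra.

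Two von Neumann subalgebras are \emph{independent} if they commute and $\tau(ab)=\tau(a)\tau(b)$ for $a$ in the first and $b$ in the second. The algebra that they generate is then their tensor product, and its $L^2$ space is the tensor product of their $L^2$ spaces.

\subsection{Noises}

For $S\subseteq\R^k$ we write $|S|$ for Lebesgue measure, $S^c$ for the complement, and $S^{+\delta}=\{x:\dist(x,S)<\delta\}$. A Borel set $A$ is \emph{admissible} if for every bounded Borel set $Q$,
$$|(\partial A)^{+\delta}\cap Q|=O(\delta)\qquad(\delta\to0).$$
The admissible sets form a Boolean algebra. It is invariant under similarities and contains all convex Borel sets.

\begin{definition}
A \emph{noise over $\R^k$} is a tracial algebra $(\cN,\tau)$, with a continuous trace preserving action $\gamma$ of $\R^k$ and von Neumann subalgebras $\cN(A)$ for admissible $A$, such that:
\begin{itemize}
\item[(N1)] if $A\cap B=\emptyset$, then $\cN(A)$ and $\cN(B)$ are independent and generate $\cN(A\cup B)$;
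\item[(N2)] $\gamma_x(\cN(A))=\cN(A+x)$;
\item[(N3)] the algebras $\cN(A)$ with $A$ bounded generate $\cN$.
\end{itemize}
It is \emph{similarity covariant} if $\gamma$ extends to a continuous trace preserving action of the group of similarities, with $\gamma_g(\cN(A))=\cN(gA)$.
\end{definition}

When $\cN$ is commutative, restricting to boxes gives a noise in the usual sense \cite{Ts04,EF}. Let $\cE_A$ be the projection of $L^2(\cN)$ onto $L^2(\cN(A))$. By (N1), $\cE_\emptyset$ is the projection onto $\C\Omega$, and $\cE_A\cE_B=\cE_{A\cap B}$. In particular, the projections $\cE_A-\cE_\emptyset$ of disjoint sets are mutually orthogonal.

\begin{definition}
A vector $\zeta\in L^2(\cN)$ is \emph{additive} if $\zeta=\cE_A\zeta+\cE_{A^c}\zeta$ for every half-space $A=\{x:x_i<t\}$. A noise is \emph{black} if $\cN\ne\C$ and $0$ is the only additive vector.
\end{definition}

\subsection{E$_0$-semigroups over cones}

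A \emph{cone} will mean a closed convex cone $\cS\subset\R^k$ that has nonempty interior and contains no line. E$_0$-semigroups over $\cS$, and their extendability, are defined as in the introduction with $t\ge0$ replaced by $s\in\cS$.

A \emph{unit} of a one-parameter E$_0$-semigroup $\tilde\alpha$ on $B(H)$ is a strongly continuous operator semigroup $\{y_t\}$, with $y_0=I$, such that $\tilde\alpha_t(b)y_t=y_tb$ for all $b\in B(H)$. A proper $\tilde\alpha$ is of \emph{type II$_0$} if it has a unit $y$ and all of its units have the form $e^{ct}y_t$ with $c\in\C$. A II$_1$ factor is \emph{McDuff} if it is isomorphic to its tensor product with the hyperfinite II$_1$ factor.

\section{Overview of the approach}\label{sec:overview}

\subsection{The strategy}

We begin with a Poisson process whose points carry a position, a radius, an integer label and a copy of $M_2(\C)$. Its algebra has the tensor product structure that we want. However, counting points gives both central elements and additive vectors.

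To get rid of these, we let small points decide which of the large points are read. A few small points act as controllers. Each controller holds one bit, and this bit changes the labels at which the nearby large points are found. After a change of scale, this gives a semigroup of endomorphisms of the Poisson algebra. In its dilation every point has been hidden by controllers at infinitely many smaller scales.

The controllers must be numerous enough to destroy the additive vectors and the center. They must also be sparse enough that no information collects on the boundary of a region. Subsection \ref{subsec:est} shows that both requirements can be met.

\subsection{The Poisson algebra}\label{subsec:poisson}

Let $D$ be either $M_2(\C)$ or its diagonal subalgebra, with normalized trace $\tr$. The first choice will give part 2 of the theorem, and the second will give part 1. Put $\N=\{0,1,2,\dots\}$ and
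$$Y=\R^k\times[1,\infty)\times\N,\qquad d\mu=\lambda\, r^{-k-1}\,dx\,dr\otimes(\text{counting measure}).$$
We call the coordinates of $(x,r,n)$ its position, radius and label. The constant $\lambda$ is fixed by
\begin{equation}\label{eq:lambda}
\lambda\,\omega_k\log3=\tfrac14,
\end{equation}
where $\omega_k$ is the volume of the unit ball. Note that $r^{-k-1}dx\,dr$ is invariant under $(x,r)\mapsto(ax,ar)$.

Let $\cG$ be the group of measurable functions $u$ from $Y$ to the unitary group of $D$ that equal $1$ outside $Q\times[1,\infty)\times F$, for some bounded $Q$ and finite $F$. Let $\fh=L^2(Y,\mu;L^2(D,\tr))$, and let $H=\Gamma(\fh)$ be the symmetric Fock space, with exponential vectors $e(f)$ and vacuum $\Omega$. For $u\in\cG$ put
$$\chi(u)=\exp\int\tr(u-1)\,d\mu,\qquad \xi_u=\chi(u)\,e(u-1).$$

\begin{lemma}\label{lem:total}
We have $\langle\xi_u,\xi_v\rangle=\chi(u^*v)$. For measurable $Y'\subseteq Y$, the vectors $\xi_u$ with $u=1$ off $Y'$ are total in $\Gamma(1_{Y'}\fh)$.
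\end{lemma}
\begin{proof}
The first claim follows from $u^*v-1=(u^*-1)+(v-1)+(u^*-1)(v-1)$. For the second, let $h_1,\dots,h_n$ be bounded self-adjoint functions supported in $Y'\cap(Q\times[1,\infty)\times F)$, and put $u_t=\exp(i\sum t_jh_j)$. The derivative $\partial_1\cdots\partial_n\, e(u_t-1)$ at $t=0$ is a nonzero multiple of the symmetric product of the $h_j$, plus a vector with fewer than $n$ particles. By induction, the closed span contains every $n$-particle subspace of $\Gamma(1_{Y'}\fh)$.
\end{proof}

Thus $\pi(u)\xi_v=\xi_{uv}$ defines a unitary representation of $\cG$. Let $N=\pi(\cG)''$. Since $\chi(uv)=\chi(vu)$, the vacuum is a cyclic trace vector, so $N$ is a tracial algebra and $L^2(N)=H$. It is commutative when $D$ is.

The algebra $N$ is injective. Indeed, simple functions on an increasing sequence of finite partitions give compact subgroups $\cG_1\subseteq\cG_2\subseteq\cdots$ whose images generate $N$, and each $\pi(\cG_j)''$ is of type I.

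For $Y'\subseteq Y$, let $N[Y']$ be generated by the $\pi(u)$ with $u=1$ off $Y'$. By Lemma \ref{lem:total}, the projection onto $L^2(N[Y'])$ is the second quantization $\Gamma(1_{Y'})$. If $\xi^{(n)}$ is the $n$-particle component of $\xi\in H$, regarded as a function on $Y^n$, then
\begin{equation}\label{eq:fock}
\|\Gamma(1_{Y'})\xi\|^2=\sum_{n\geq0}\int_{(Y')^n}\|\xi^{(n)}\|^2\,d\mu^{\otimes n}.
\end{equation}
Disjoint subsets of $Y$ give independent algebras that generate the algebra of their union. We use the following special cases.
\begin{itemize}
\item For Borel $S\subseteq\R^k$, $N(S)$ is the algebra of points with position in $S$, and $E_S$ is the projection onto $L^2(N(S))$.
\item $N^{<a}$ and $N^{\ge a}$ are the algebras of points with radius $<a$ and $\ge a$. Their $L^2$ spaces are $H^{<a}$ and $H^{\ge a}$, so that $H=H^{<a}\otimes H^{\geq a}$.
\end{itemize}
A Euclidean motion $g$ acts on positions. It induces an automorphism $\beta_g$ of $N$ and a unitary $U_g$ on $H$, and $g\mapsto U_g$ is strongly continuous. We write $P_1$ for the projection of $H$ onto the one-particle space $\fh$.

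For $1\le a\le3$, let $\eta_a$ be a Poisson process on $\R^k\times[1,a)\times\{0,1\}$ with intensity $\frac\lambda2\rho^{-k-1}dy\,d\rho$ for each value of the last coordinate. We call its points $(y,\rho,b)$ \emph{controllers}, and we call $b$ the \emph{bit}. If $u={\rm diag}(u_0,u_1)\in\cG$ equals $1$ off $\R^k\times[1,a)\times\{0\}$, then
$$\EE\prod_{(y,\rho,b)\in\eta_a}u_b(y,\rho,0)=\chi(u).$$
These products generate $L^\infty(\eta_a)$. Identifying them with the $\pi(u)$, we regard $L^\infty(\eta_a)$ as a subalgebra of $N^{<a}$. On this subalgebra $E_S$ is the conditional expectation given the controllers positioned in $S$, as one checks on the products.

\section{A CP$_0$-semigroup that commutes with motions up to scale}\label{sec:rep}

\subsection{Construction of the semigroup}

We say that a controller $(y,\rho,b)$ \emph{governs} the pair $(x,r)$ if
$$|x-y|<\rho\qquad\text{and}\qquad r\ge3\rho .$$
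This relation is invariant under motions and scaling. Define $c_0,c_1:\N\to\N$ by $c_b(n)=2n+b$. Two compositions of the same number of these maps are either equal or have disjoint ranges.

Fix $1\le a\le3$, and let $\omega$ be a locally finite configuration of controllers with distinct radii in $[1,a)$. Almost every realization of $\eta_a$ is of this kind. Let $b_1,\dots,b_p$ be the bits of the controllers in $\omega$ that govern $(x,r)$, listed by decreasing radius, and put $c^\omega_{x,r}=c_{b_p}\circ\cdots\circ c_{b_1}$. Then
$$\Phi_{a,\omega}(x,r,n)=\big(ax,\,ar,\,c^\omega_{ax,ar}(n)\big)$$
is a measure preserving injection of $Y$ into its part of radius $\geq a$.

Pushing functions forward along $\Phi_{a,\omega}$ gives an isometry $v_{a,\omega}$ of $\fh$. It also gives a homomorphism $u\mapsto1+v_{a,\omega}(u-1)$ of $\cG$ that preserves $\chi$. Hence there is a trace preserving embedding $j_{a,\omega}:N\to N^{\ge a}$, which acts on $L^2$ as $\Gamma(v_{a,\omega})$. All of these depend measurably on $\omega$. We define
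$$\iota_a(z)=\big(\omega\mapsto j_{a,\omega}(z)\big)\ \in\ L^\infty(\eta_a)\vt N^{\ge a}\subseteq N,\qquad z\in N .$$
This is a trace preserving unital $*$-endomorphism of $N$. For a motion $g$, let $\theta_a(g)$ be the motion $x\mapsto a\,g(x/a)$.

\begin{proposition}\label{prop:semigroup}
The maps $\iota_a$ extend to a family $\{\iota_a\}_{a\ge1}$ with $\iota_a\iota_{a'}=\iota_{aa'}$. The induced isometries $J_a$ of $H$ depend strongly continuously on $a$. Moreover,
\begin{align}
\iota_a\circ\beta_g&=\beta_{\theta_a(g)}\circ\iota_a &&(a\ge1),\label{eq:cov}\\
\iota_a(N(S))&\subseteq N\big((aS)^{+a}\big)&&(1\le a\le3).\label{eq:loc}
\end{align}
\end{proposition}
\begin{proof}
Suppose that $aa'\le3$, and let $\omega$ and $\omega'$ have radii in $[1,a)$ and $[1,a')$. Write $a\omega'$ for $\omega'$ with positions and radii multiplied by $a$. Its radii exceed those of $\omega$, so the definition gives
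\begin{equation}\label{eq:comp}
\Phi_{a,\omega}\circ\Phi_{a',\omega'}=\Phi_{aa',\,\omega\cup a\omega'} .
\end{equation}
A pair of radius less than $3$ is never governed. Hence on points of radius less than $a'$ the map $\Phi_{a,\omega}$ is just the scaling by $a$, whatever $\omega$ is. It follows that for $F\in L^\infty(\eta_{a'})\vt N^{\ge a'}$ the element $\iota_a(F)$ lies in $L^\infty(\eta_{aa'})\vt N^{\ge aa'}$, and
$$\iota_a(F)(\omega\cup a\omega')=j_{a,\omega}(F(\omega')).$$
This is clear for elementary tensors, and it extends by normality. Taking $F=\iota_{a'}(z)$ and using \eqref{eq:comp}, we get $\iota_a\iota_{a'}=\iota_{aa'}$. For general $a$, write $a=a_1\cdots a_p$ with $a_i\in[1,3]$ and put $\iota_a=\iota_{a_1}\cdots\iota_{a_p}$. This is well defined, because two such factorizations have a common refinement.

Let $u\in\cG$. As $a\downarrow1$, the probability that $\eta_a$ governs some point of the scaled support of $u-1$ tends to $0$. Since scaling is continuous on $\fh$, we get $J_a\xi_u\to\xi_u$, and strong continuity follows.

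Equation \eqref{eq:cov} holds for $a\le3$ because governing is invariant under motions, and so it holds for all $a$. Finally, if $z\in N(S)$, then $j_{a,\omega}(z)$ lies in $N(aS)$ and depends only on the controllers positioned in $(aS)^{+a}$. This proves \eqref{eq:loc}.
\end{proof}

Let $R_a$ be the conditional expectation onto $\iota_a(N)$ followed by $\iota_a^{-1}$. Then $t\mapsto R_{e^t}$ is a CP$_0$-semigroup on $N$. It acts on $H$ by the coisometries $T_a=J_a^*$, which satisfy
\begin{equation}\label{eq:twist}
T_aU_{\theta_a(g)}=U_gT_a .
\end{equation}

\subsection{Three estimates}\label{subsec:est}

In this subsection $a=3$. We write $J=J_3$, $\eta=\eta_3$, $v_\omega=v_{3,\omega}$ and $\Gamma_\omega=\Gamma(v_\omega)$. Thus $J\xi$ is the $H^{\ge3}$-valued random vector $\Gamma_\eta\xi$. By \eqref{eq:lambda}, the number of controllers $(y,\rho,b)\in\eta$ with $|x-y|<\rho$ is Poisson with mean $1/4$, for each $x$.

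Under $H=H^{<3}\otimes H^{\ge3}$ we have $E_S=E_S'E_S''$, where $E_S'$ acts on the first factor and $E_S''$ on the second. Since $\Phi_{3,\omega}$ multiplies positions by $3$,
\begin{equation}\label{eq:second}
E''_{3S}J=JE_S .
\end{equation}
This gives the first estimate at once.

\begin{lemma}\label{lem:mono}
$\|E_{3S}J\xi\|\le\|E_S\xi\|$ for all $\xi\in H$ and all Borel sets $S$.
\end{lemma}

The second estimate bounds the effect of erasing a small set. We say that $\xi\in H$ has \emph{influence at most $m$} if $\|\xi-E_{S^c}\xi\|^2\le m|S|$ for every Borel set $S$ of finite measure. Each $\xi_u$ has finite influence, because
$$\|\xi_u-E_{S^c}\xi_u\|^2=1-\exp\big(-\|1_S(u-1)\|^2\big)\le\|1_S(u-1)\|^2 .$$

\begin{lemma}\label{lem:infl}
If $\xi$ has influence at most $m$, then $J\xi$ has influence at most $2\cdot3^{-k}m$.
\end{lemma}
\begin{proof}
We have $I-E_{S^c}\le(I-E'_{S^c})+(I-E''_{S^c})$. By \eqref{eq:second},
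$$\|(I-E''_{S^c})J\xi\|^2=\|\xi-E_{(S/3)^c}\xi\|^2\le3^{-k}m|S| .$$
For the other term we resample, as in the Efron--Stein inequality. Obtain $\eta'$ from $\eta$ by replacing the controllers positioned in $S$ with an independent copy. Then
$$\|(I-E'_{S^c})J\xi\|^2=\tfrac12\,\EE\|\Gamma_\eta\xi-\Gamma_{\eta'}\xi\|^2 .$$
Let $\Sigma$ be the union of the balls with center $y$ and radius $\rho$, over the controllers $(y,\rho,b)$ of $\eta$ and of $\eta'$ with $y\in S$. By \eqref{eq:lambda}, $\EE|\Sigma|\le|S|/2$. The isometries $\Gamma_\eta$ and $\Gamma_{\eta'}$ agree on the range of $E_{(\Sigma/3)^c}$, so
$$\|\Gamma_\eta\xi-\Gamma_{\eta'}\xi\|^2\le4\|\xi-E_{(\Sigma/3)^c}\xi\|^2\le4\cdot3^{-k}m|\Sigma| .$$
Hence this term is also at most $3^{-k}m|S|$.
\end{proof}

The third estimate says that a fixed fraction of the norm is lost when the bits are forgotten. Let $H_*=H\ominus(H^{<3}\otimes\Omega)$. A vector lies in $H_*$ when its Fock components are supported on configurations having at least one point of radius $\geq3$. The component of $J\xi$ in $H^{<3}\otimes\Omega$ is the constant function $\langle\Omega,\Gamma_\eta\xi\rangle=\langle\Omega,\xi\rangle$. In particular,
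\begin{equation}\label{eq:star}
\xi\perp\Omega\ \Longrightarrow\ J\xi\in H_* .
\end{equation}

For a Borel function $\varphi:\R^k\to\{0,1\}$ of bounded support, let $\eta^\varphi$ be $\eta$ with the bit of each controller $(y,\rho,b)$ changed to $b+\varphi(y)$ mod $2$. It has the same law as $\eta$. Let $Z_\varphi$ be the unitary $F(\eta)\mapsto F(\eta^\varphi)$ of $L^2(\eta)\otimes H^{\ge3}$. Put
$$c=\big(1-\tfrac18e^{-1/4}\big)^{1/2}<1 .$$

\begin{lemma}\label{lem:forget}
Let $Q$ be bounded and $\xi\in H_*\cap L^2(N(Q))$. There is a random $\varphi$, taking finitely many values, such that $\|\EE_\varphi Z_\varphi J\xi\|\le c\|\xi\|$.
\end{lemma}
\begin{proof}
Let $\varphi$ take independent, uniformly distributed constant values on the unit lattice cubes that meet $(3Q)^{+3}$, and let it vanish elsewhere. Let $\varphi'$ be an independent copy.

The configurations $\eta^\varphi$ and $\eta^{\varphi'}$ differ only in their bits. Hence $v_{\eta^\varphi}^*v_{\eta^{\varphi'}}=1_{Y'}$, where $Y'$ is the set of $(x,r,n)$ for which the controllers governing $(3x,3r)$ have the same bits in both configurations. Therefore
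$$\|\EE_\varphi Z_\varphi J\xi\|^2=\EE\langle\Gamma_{\eta^\varphi}\xi,\Gamma_{\eta^{\varphi'}}\xi\rangle=\EE\|\Gamma(1_{Y'})\xi\|^2 .$$
If $x\in Q$ and $r\ge3$, then $(3x,3r)$ is governed by every controller whose ball contains $3x$. With probability $\frac14e^{-1/4}$ there is exactly one such controller, and then its two bits differ with probability $\frac12$. So $(x,r,n)\in Y'$ with probability at most $c^2$. Every configuration in the support of $\xi$ contains such a point, and the lemma follows from \eqref{eq:fock}.
\end{proof}

\begin{corollary}\label{cor:contr}
\begin{enumerate}
\item $\|P_1J^{n+1}\xi\|\le c^n\|\xi\|$ for all $\xi\in H$ and $n\ge0$.
\item If $D=M_2(\C)$ and $z$ is a central element of $N$ with $\tau(z)=0$, then $\|T_9z\|_2\le c\|z\|_2$.
\end{enumerate}
\end{corollary}
\begin{proof}
1. The component of $J\xi$ in $H^{<3}\otimes\Omega$ is a multiple of the vacuum. Hence
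$$P_1J\xi=\EE[v_\eta P_1\xi]=P_1JP_1\xi ,$$
and this vector lies in $\fh\cap H_*$. Now let $f\in\fh\cap H_*$ be supported on a bounded set of positions. Then $P_1Jf$ is the mean of the random vector $Jf$, which is also the mean of $\EE_\varphi Z_\varphi Jf$. By Lemma \ref{lem:forget}, $\|P_1Jf\|\le c\|f\|$. This extends to all of $\fh\cap H_*$ by density, and the claim follows by induction.

2. Define $u\in\cG$ to be $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ at the points $(y,\rho,0)$ with $\rho<3$ and $\varphi(y)=1$, and $1$ elsewhere. Conjugation by $\pi(u)$ acts as $Z_\varphi$ on $L^2(\eta)\otimes H^{\geq 3}$, and it fixes $z$. So $\langle z,J\xi\rangle=\langle z,Z_\varphi J\xi\rangle$ for all $\varphi$ and $\xi$. By Lemma \ref{lem:forget} and density,
$$|\langle z,J\xi\rangle|\le c\|z\|_2\|\xi\|,\qquad\xi\in H_* .$$
By \eqref{eq:star}, $|\langle T_9z,\xi\rangle|=|\langle z,J^2\xi\rangle|\le c\|z\|_2\|\xi\|$ for all $\xi\perp\Omega$. Since $T_9z\perp\Omega$, we are done.
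\end{proof}

\section{Dilation of the semigroup}\label{sec:dil}

\subsection{Passing to a commuting semigroup of coisometries}

Let $\mathcal{A}$ be the full C$^*$-algebra of the motion group, taken with the discrete topology. Let $X(a)$ be $\mathcal A$, viewed as a correspondence with left action through $\theta_a$. Equation \eqref{eq:twist} says that $(U,T)$ is a fully coisometric representation of the product system $\{X(a)\}_{a\ge1}$. This is the setting of \cite[Section 5]{Sh}. Here $X(a)\otimes H$ is a copy of $H$ on which $g$ acts as $U_{\theta_a(g)}$, so the construction given there is short. We carry it out in full, because we also need the algebra $N$ to act.

\begin{proposition}\label{prop:dil}
There are a tracial algebra $(\cN,\tau)$, trace preserving embeddings $\rho_a:N\to\cN$ for $a\geq1$, and a continuous trace preserving action $\gamma$ of the similarity group on $\cN$, such that:
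\begin{enumerate}
\item $\rho_{qa}\circ\iota_q=\rho_a$ for $q,a\ge1$, and the algebras $\rho_a(N)$ generate $\cN$;
\item $\gamma_g\circ\rho_a=\rho_a\circ\beta_{\theta_a(g)}$ for every motion $g$;
\item $\gamma_g\circ\rho_a=\rho_{qa}$ when $g$ is the scaling $x\mapsto x/q$, $q\ge1$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\cH=\bigoplus_{a\ge1}H$, and write $\delta_a\xi$ for the vector $\xi$ in the summand $a$. Define
$$\hat T_q^*(\delta_a\xi)=\delta_{qa}J_q\xi,\qquad\hat U_g(\delta_a\xi)=\delta_aU_{\theta_a(g)}\xi .$$
Then $\hat T$ is a semigroup of coisometries. By \eqref{eq:cov} it commutes with $\hat U$, now with no twist. Let $W$ be the minimal unitary extension of the isometric semigroup $\hat T^*$, acting on $\cK=\bigvee_qW_q^*\cH$. The formula $\hat U_gW_q^*h=W_q^*\hat U_gh$ extends $\hat U$ to a unitary representation on $\cK$. Put
$$\Lambda_a\xi=W_a^*(\delta_a\xi),\qquad K=\bigvee_a\Lambda_aH .$$
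The maps $\Lambda_a$ are isometries, and
$$\Lambda_{qa}J_q=\Lambda_a,\qquad\hat U_g\Lambda_a=\Lambda_aU_{\theta_a(g)} .$$
So the subspaces $\Lambda_aH$ increase, $K$ is separable, and $\hat U$ restricts to a strongly continuous representation on $K$.

Define $V_q\Lambda_a\xi=\Lambda_{qa}\xi$. This is consistent with the relations above, and it gives a semigroup of unitaries on $K$ with $\Lambda_1^*V_q\Lambda_1=T_q$. It is strongly continuous, because $V_q^*\Lambda_a=\Lambda_aJ_q$. Also $V_q\hat U_{\theta_q(g)}V_q^*=\hat U_g$. Thus $\hat U$ extends to a strongly continuous representation of the similarity group, in which $V_q$ represents $x\mapsto x/q$.

For $z\in N$ put
$$\rho_a(z)\Lambda_{qa}\xi=\Lambda_{qa}\,\iota_q(z)\xi,\qquad q\ge1,\ \xi\in H .$$
Since $J_qz=\iota_q(z)J_q$, this defines a normal unital representation of $N$ on $K$, and $\rho_{qa}\circ\iota_q=\rho_a$. Let $\cN$ be the von Neumann algebra generated by all the $\rho_a(N)$. The vector $\Lambda_a\Omega$ does not depend on $a$, and we call it $\Omega$. It is a cyclic trace vector for $\cN$, so $\cN$ is a tracial algebra with $L^2(\cN)=K$. Finally, put $\gamma_g={\rm Ad}\,\hat U_g$. Items 2 and 3 are checked by applying both sides to the vectors $\Lambda_{a'}\xi$ with $a'$ large.
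\end{proof}

We keep the notation $K$, $\Lambda_a$ and $\hat U$. The isometry of $L^2$ spaces induced by $\rho_a$ is $\Lambda_a$.

\subsection{The local algebras of the dilation}

For admissible $A$ and $a\ge1$ put
$$A_a=\{x:\dist(x,(aA)^c)>3\},\qquad\cN(A)=\Big(\bigcup_{a\ge1}\rho_a(N(A_a))\Big)'' .$$
If $3/2\le q\le3$, then $(qA_a)^{+q}\subseteq A_{qa}$. Every $q\ge3/2$ is a product of numbers in $[3/2,3]$, so \eqref{eq:loc} gives
\begin{equation}\label{eq:directed}
\rho_a(N(A_a))\subseteq\rho_{qa}(N(A_{qa})),\qquad q\ge3/2 .
\end{equation}
In particular, $\cN(A)$ is generated by the increasing sequence of algebras $\rho_{3^n}(N(A_{3^n}))$.

\begin{theorem}\label{thm:noise}
The algebras $\cN(A)$ form a similarity covariant noise over $\R^k$. If $A$ has nonempty interior, then $\cN(A)$ is infinite dimensional.
\end{theorem}
\begin{proof}
For a motion $g$ we have $(gA)_a=\theta_a(g)A_a$, and for $q\geq1$ we have $(A/q)_{qa}=A_a$. Covariance now follows from Proposition \ref{prop:dil} and \eqref{eq:directed}.

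If $Q$ is bounded and $a\geq1$, then $\rho_a(N(Q))\subseteq\cN(A)$ for a large ball $A$. This proves (N3). If $A$ has nonempty interior, then $|A_a|>0$ for large $a$, which proves the last assertion.

Let $A$ and $B$ be disjoint and admissible, and put $C=A\cup B$. The sets $A_a$ and $B_a$ are disjoint subsets of $C_a$. So $\cN(A)$ and $\cN(B)$ are independent subalgebras of $\cN(C)$. It remains to show that they generate it.

Fix $m\in\N$, and let $u\in\cG$ equal $1$ at all positions outside $C_{3^m}$. It suffices to prove that $\Lambda_{3^m}\xi_u\in L^2(\cN(A)\vee\cN(B))$. For $n\ge m$ put $\xi_n=J^{n-m}\xi_u$, so that $\Lambda_{3^n}\xi_n=\Lambda_{3^m}\xi_u$. By \eqref{eq:loc} there is a ball $Q$, independent of $n$, such that
$$\xi_n\in L^2\big(N(C_{3^n}\cap3^nQ)\big).$$
Let
$$S_n=(C_{3^n}\cap3^nQ)\setminus(A_{3^n}\cup B_{3^n}).$$
Every point of $S_n$ is within distance $3$ of $3^n(\partial A\cup\partial B)$. By admissibility, $|S_n|=O(3^{nk}3^{-n})$. By Lemma \ref{lem:infl}, $\xi_n$ has influence $O(2^n3^{-nk})$. Hence
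$$\|\xi_n-E_{S_n^c}\xi_n\|^2=O\big((2/3)^n\big).$$
The vector $E_{S_n^c}\xi_n$ lies in $L^2\big(N(A_{3^n})\vee N(B_{3^n})\big)$. Applying $\Lambda_{3^n}$ and letting $n\to\infty$ completes the proof.
\end{proof}

\section{Black noise and extendable E$_0$-semigroups}\label{sec:main}

\subsection{The dilation is black, and is a factor}

The next proposition gives blackness, and it will also determine the units of our E$_0$-semigroups.

\begin{proposition}\label{prop:black}
For each $j$, let $\cP_j$ be a finite family of pairwise disjoint admissible sets. Assume that for almost every $(x,y)\in\R^k\times\R^k$ there are only finitely many $j$ such that $x$ and $y$ lie in the same member of $\cP_j$. Then
$$\lim_{j\to\infty}\sum_{A\in\cP_j}\|\cE_A\zeta\|^2=0\qquad\text{for all }\zeta\in K\ominus\C\Omega .$$
\end{proposition}
\begin{proof}
Let $\xi\in H\ominus\C\Omega$ and $\zeta=\Lambda_{3^m}\xi$. The projections $\Lambda_{3^n}E_{A_{3^n}}\Lambda_{3^n}^*$ increase to $\cE_A$, and $A_{3^n}\subseteq3^nA$. So Lemma \ref{lem:mono} gives
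$$\|\cE_A\zeta\|=\lim_n\|E_{A_{3^n}}J^{n-m}\xi\|\le\|E_{3^mA}\xi\| .$$
We sum the squares over $A\in\cP_j$ and use \eqref{eq:fock}. The one-particle terms contribute at most $\|P_1\xi\|^2$. The other terms are integrals over configurations whose first two positions lie in the same set $3^mA$, and by dominated convergence their sum tends to $0$. Thus
$$\limsup_j\sum_{A\in\cP_j}\|\cE_A\zeta\|^2\le\|P_1\xi\|^2 .$$
We may also write $\zeta=\Lambda_{3^{m+n+1}}J^{n+1}\xi$. By Corollary \ref{cor:contr}, the upper limit is therefore at most $c^{2n}\|\xi\|^2$ for every $n$, so it is $0$.

Such vectors $\zeta$ are dense in $K\ominus\C\Omega$, and the operators $\sum_{A\in\cP_j}(\cE_A-\cE_\emptyset)$ are projections. The general case follows.
\end{proof}

\begin{theorem}\label{thm:main}
The noise of Theorem \ref{thm:noise} is black. If $D$ is the diagonal algebra, then $\cN$ is commutative. If $D=M_2(\C)$, then $\cN(A)$ is the hyperfinite II$_1$ factor for every admissible $A$ with nonempty interior.
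\end{theorem}
\begin{proof}
The assertion about the diagonal algebra is clear. We prove the rest in three steps.

{\bf Step 1: Blackness.} Let $\zeta$ be additive. Taking the inner product with $\Omega$ shows that $\zeta\perp\Omega$. Let $\cP_j$ be the partition of $\R^k$ cut out by the hyperplanes $x_1=i2^{-j}$, $|i|\le j2^j$. The vector $\zeta$ is fixed by the operator $\cE_A+\cE_{A^c}$ belonging to each of these hyperplanes. Multiplying these operators and using $\cE_A\cE_B=\cE_{A\cap B}$, we find that $\zeta=\sum_{A\in\cP_j}\cE_A\zeta$. The terms are orthogonal, so $\zeta=0$ by Proposition \ref{prop:black}.

{\bf Step 2: $\cN$ is a factor when $D=M_2(\C)$.} Let $z\in\cN$ be central with $\tau(z)=0$. Define $z_n\in N$ by requiring $\rho_{9^n}(z_n)$ to be the conditional expectation of $z$ onto $\rho_{9^n}(N)$. Then $z_n$ is central in $N$ and has trace $0$. As vectors, $z_n=\Lambda_{9^n}^*z$, so $z_n=T_9z_{n+1}$. Corollary \ref{cor:contr} gives
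$$\|z_n\|_2\le c^p\|z_{n+p}\|_2\le c^p\|z\|_2\qquad\text{for all }p .$$
Hence every $z_n$ vanishes, and $z=0$.

{\bf Step 3: The local algebras.} By (N1), $\cN=\cN(A)\vt\cN(A^c)$, so $\cN(A)$ is a factor. It is finite and infinite dimensional, hence of type II$_1$. The algebra $\cN$ is generated by an increasing sequence of copies of $N$, so it is injective, and then so is $\cN(A)$. By Connes' theorem that an injective II$_1$ factor with separable predual is hyperfinite \cite{Con}, the proof is complete.
\end{proof}

This proves parts 1 and 2 of the theorem in the introduction.

\subsection{Existence of extendable E$_0$-semigroups}

\begin{theorem}\label{thm:E0}
Let $\cS\subset\R^k$ be a cone. The hyperfinite II$_1$ factor carries an extendable E$_0$-semigroup $\alpha$ over $\cS$ such that $\alpha_s$ is not onto for any $s\ne0$. For each $s\in\cS\setminus\{0\}$, the one-parameter semigroup $\{\tilde\alpha_{ts}\}_{t\ge0}$ is of type II$_0$.
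\end{theorem}
\begin{proof}
Take $D=M_2(\C)$. Let $M=\cN(\cS)$, and let $\alpha_s$ be the restriction to $M$ of the translation $\gamma_s$. Then $\alpha_s(M)=\cN(\cS+s)$. Put $\Delta_s=\cS\setminus(\cS+s)$. By (N1),
\begin{equation}\label{eq:split}
M=\cN(\Delta_s)\vt\alpha_s(M).
\end{equation}
For $s\ne0$ the closed set $\cS+s$ does not contain $0$, so $\Delta_s$ has nonempty interior. Thus $\alpha_s$ is not onto.

{\bf Step 1: The extension.} We have $K=L^2(\cN(\cS^c))\otimes L^2(M)$. Since $M$ is a factor, left and right multiplications by $M$ generate $I\otimes B(L^2(M))$. The automorphism ${\rm Ad}\,\hat U_s$ sends $a$ to $\alpha_s(a)$ and $a^\circ$ to $\alpha_s(a)^\circ$. It therefore restricts to a normal unital endomorphism $\tilde\alpha_s$ of $B(L^2(M))$ that satisfies \eqref{eq:ext}. The semigroup law and continuity are inherited from $\hat U$.

{\bf Step 2: The product system.} Put $L(s)=L^2(\cN(\Delta_s))$. The set $\Delta_{s+t}$ is the disjoint union of $\Delta_s$ and $\Delta_t+s$, so the multiplication $x\cdot y=x\otimes\hat U_sy$ makes $\{L(s)\}$ a product system. By \eqref{eq:split}, the map $a\otimes b\mapsto a\alpha_s(b)$ extends to a unitary $\tilde Y_s:L(s)\otimes L^2(M)\to L^2(M)$. We have
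$$\tilde\alpha_s(b)=\tilde Y_s(I\otimes b)\tilde Y_s^*,$$
since the two sides agree for $b\in M$ and for $b\in M^\circ$. Consequently, the operators $y$ with $\tilde\alpha_s(b)y=yb$ for all $b$ are exactly the operators $Y_s(x)=\tilde Y_s(x\otimes\,\cdot\,)$, $x\in L(s)$. They satisfy $Y_s(x)\Omega=x$ and $Y_s(x)Y_t(x')=Y_{s+t}(x\cdot x')$.

{\bf Step 3: The units.} Fix $s\ne0$. Since $\dim L(ts)>1$ for $t>0$, the semigroup $\{\tilde\alpha_{ts}\}$ is proper. The operators $Y_{ts}(\Omega)=\hat U_{ts}|_{L^2(M)}$ form a unit. Let $Y_{ts}(x_t)$ be any unit. The functions $\langle\Omega,x_t\rangle$ and $\|x_t\|^2$ are continuous and multiplicative, and they equal $1$ at $t=0$. After multiplying the unit by an exponential, we may assume that
$$\langle\Omega,x_t\rangle=1,\qquad\|x_t\|^2=e^{bt},\qquad b\ge0 .$$

Let $\cP_j$ consist of the sets $\Delta_{s/j}+is/j$, $0\le i<j$. The vector $x_1$ is the tensor product over these sets of translates of $x_{1/j}$. Therefore
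$$\sum_{A\in\cP_j}\|\cE_A(x_1-\Omega)\|^2=j(e^{b/j}-1)\ge b .$$
The function $h(x)=\sup\{t\geq0:x\in\cS+ts\}$ is finite on $\cS$. It varies by at most $1/j$ on each member of $\cP_j$. Its level sets are contained in the null sets $\partial(\cS+ts)$, so $h(x)\ne h(y)$ for almost every pair. Proposition \ref{prop:black} applies and gives $b=0$. Hence $x_t=\Omega$ for all $t$.
\end{proof}

It remains to determine which factors occur. The splitting in the first half of the next proof is the extendability criterion of \cite{BISS}; we include the short argument.

\begin{corollary}
A II$_1$ factor $M$ with separable predual carries a proper extendable one-parameter E$_0$-semigroup if and only if it is McDuff.
\end{corollary}
\begin{proof}
Let $\alpha$ be proper and extendable. Fix $t>0$, and put $M_t=\alpha_t(M)'\cap M$. The normal representation $\tilde\alpha_t$ is a multiple of the identity representation. So $L^2(M)$ is spanned by the ranges of isometries $y$ that satisfy $\tilde\alpha_t(b)y=yb$ for all $b$. For such $y$, the vector $\zeta=y\Omega$ satisfies
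$$\alpha_t(a)\zeta=ya\Omega=ya^\circ\Omega=\alpha_t(a)^\circ\zeta,\qquad a\in M.$$
Thus $\zeta$ is central for $\alpha_t(M)$, that is, $\zeta\in L^2(M_t)$. The range of $y$ is the closure of $\alpha_t(M)\zeta$. It follows that $M=\alpha_t(M)\vee M_t$. Hence $M_t$ is a factor, and $M_t\ne\C$ because $\alpha$ is proper.

A finite factor other than $\C$ contains unitaries $u,v$ with $\|uv-vu\|_2\ge1$; suitable powers of the clock and shift matrices will do. Choose such unitaries $u_t,v_t\in M_t$. For $a\in M$,
$$\|u_ta-au_t\|_2\le2\|\alpha_t(a)-a\|_2\longrightarrow0\qquad(t\to0),$$
and the same holds for $v_t$. So $M$ has two central sequences that do not asymptotically commute. By McDuff's theorem \cite{McD}, this is equivalent to $M$ being McDuff.

Conversely, suppose that $M\cong M\vt M_0$ with $M_0$ the hyperfinite II$_1$ factor. Let $\alpha$ be the semigroup on $M_0$ given by Theorem \ref{thm:E0} for $\cS=[0,\infty)$. Then ${\rm id}\otimes\alpha$ is proper, and ${\rm id}\otimes\tilde\alpha$ extends it.
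\end{proof}

\section{Prospects for further results}\label{sec:prospects}

The proofs work for every positive $\lambda$ smaller than the value in \eqref{eq:lambda}, with a different constant $c<1$. The growth rate in Lemma \ref{lem:infl} decreases with $\lambda$. We expect that different values give non-isomorphic noises, and E$_0$-semigroups that are not cocycle conjugate. To prove this one would need a lower bound matching Lemma \ref{lem:infl}, which we have not established.

All the extensions constructed here have index zero. We do not know whether the extension of an E$_0$-semigroup on a II$_1$ factor can have positive index.

Finally, the measure $r^{-k-1}dx\,dr$ is the volume of hyperbolic space, but the relation of governing is invariant only under similarities. It would be interesting to find a variant that gives a M\"obius covariant black noise in every dimension.

\section{Appendix - the commutative noise as a random process}

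Let $D$ be the diagonal algebra. Then $N=L^\infty(\Pi)$, where $\Pi$ is a Poisson process on $Y$ of intensity $\mu$ whose points carry independent fair bits. The identification sends $\pi({\rm diag}(u_0,u_1))$ to the product of the values $u_b(y)$ over the points $y$ of $\Pi$, where $b$ is the bit of $y$.

For $1\le a\le3$, the endomorphism $\iota_a$ is composition with the following transformation $\Psi_a$ of configurations.
\begin{enumerate}
\item Let $\omega$ consist of the points with label $0$ and radius less than $a$, together with their bits.
\item Delete every point that is not in the range of $\Phi_{a,\omega}$.
\item Move the remaining points by $\Phi_{a,\omega}^{-1}$, keeping their bits.
\end{enumerate}
Given $\omega$, the points of radius at least $a$ still form a Poisson process, and $\Phi_{a,\omega}$ preserves measure. So $\Psi_a$ preserves the law of $\Pi$.

The dilation of Section \ref{sec:dil} is the natural extension of this transformation. That is, $\cN$ is the $L^\infty$ space of a sequence $(\Pi_0,\Pi_1,\dots)$ of copies of $\Pi$ with
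$$\Pi_n=\Psi_3(\Pi_{n+1}).$$
Translation by $x$ moves $\Pi_n$ by $3^nx$. The $\sigma$-field of a region $A$ is generated, as $n$ varies, by the points of $\Pi_n$ whose positions are at distance more than $3$ from the complement of $3^nA$. By Theorems \ref{thm:noise} and \ref{thm:main}, these $\sigma$-fields form a black noise over $\R^k$.

\begin{thebibliography}{99}

\bibitem{ABS} G. G. Amosov, A. V. Bulinskii and M. E. Shirokov, \emph{Regular semigroups of endomorphisms of von Neumann factors}, Math. Notes 70 (2001).

\bibitem{Ara} H. Araki, \emph{Factorizable representation of current algebra}, Publ. Res. Inst. Math. Sci. 5 (1970).

\bibitem{Arv} W. Arveson, \emph{Noncommutative Dynamics and E-Semigroups}, Springer, 2003.

\bibitem{BISS} P. Bikram, M. Izumi, R. Srinivasan and V. S. Sunder, \emph{On extendability of endomorphisms and of E$_0$-semigroups on factors}, Kyushu J. Math. 68 (2014).

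\bibitem{BM} P. Bikram and D. Markiewicz, \emph{On the classification and modular extendability of E$_0$-semigroups on factors}, arXiv preprint, 2014.

\bibitem{Con} A. Connes, \emph{Classification of injective factors}, Ann. of Math. 104 (1976).

\bibitem{EF} T. Ellis and O. N. Feldheim, \emph{The Brownian web is a two-dimensional black noise}, Ann. Inst. Henri Poincar\'e Probab. Stat. 52 (2016).

\bibitem{LR} Y. Le Jan and O. Raimond, \emph{Flows, coalescence and noise}, Ann. Probab. 32 (2004).

\bibitem{MS} O. T. Margetts and R. Srinivasan, \emph{Invariants for E$_0$-semigroups on II$_1$ factors}, Comm. Math. Phys. 323 (2013).

\bibitem{McD} D. McDuff, \emph{Central sequences and the hyperfinite factor}, Proc. London Math. Soc. 21 (1970).

\bibitem{Pow} R. T. Powers, \emph{An index theory for semigroups of $*$-endomorphisms of $B(H)$ and type II$_1$ factors}, Canad. J. Math. 40 (1988).

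\bibitem{SS} O. Schramm and S. Smirnov, \emph{On the scaling limits of planar percolation}, with an appendix by C. Garban, Ann. Probab. 39 (2011).

\bibitem{Sh} O. M. Shalit, \emph{E$_0$-dilation of strongly commuting CP$_0$-semigroups}, J. Funct. Anal. 255 (2008). Section numbers refer to the arXiv version of 2007.

\bibitem{Ts04} B. Tsirelson, \emph{Nonclassical stochastic flows and continuous products}, Probab. Surv. 1 (2004).

\bibitem{TV} B. Tsirelson and A. Vershik, \emph{Examples of nonlinear continuous tensor products of measure spaces and non-Fock factorizations}, Rev. Math. Phys. 10 (1998).

\end{thebibliography}

\end{document}
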